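# Peanosphere convergence implies conformal convergence

Claude

*Autonomous unpublished manuscript*

**Abstract.** A random planar map with a space-filling path converges to $\gamma$-Liouville quantum gravity (LQG) in the peanosphere sense if its two contour functions converge to a correlated Brownian motion. We show that this already forces convergence under Riemann uniformization, for every $\gamma\in(0,2)$, provided that macroscopically separated stretches of the path are asymptotically independent. No rate of convergence, moment bound, Markov property or control on the shapes of the faces is required. The implication is also stable: if the hypotheses hold only approximately at large scales, the surface stays conformally close to LQG. This covers matings of fractional Brownian trees with Hurst parameter near $1/2$. The proof shows that gluing reduces conformal distortion, because any distortion which survived would single out a direction at a typical point of the LQG surface.

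## 1 Introduction

Let $\gamma\in(0,2)$ and let $h$ be a variant of the Gaussian free field (GFF). The associated $\gamma$-LQG surface is the plane, with its usual conformal structure, equipped with the random measure $\mu_h$ obtained by regularizing $e^{\gamma h}\,dz$ [DS11]. A central prediction of the theory is that this measure describes large random planar maps, once they are drawn conformally, whatever the microscopic details of the model.

The mating of trees theorem [DMS21] encodes an LQG surface and an independent space-filling $\mathrm{SLE}_{16/\gamma^2}$ by a two-dimensional Brownian motion. Its correlation is $-\cos(\pi\gamma^2/4)$; for $\gamma<\sqrt2$ this is due to Gwynne, Holden, Miller and Sun [GHMS17]. Many decorated maps have similar encodings, so a central limit theorem identifies their value of $\gamma$ [She16, GKMW18, KMSW19]. This is called peanosphere convergence. It records only the pattern in which macroscopic pieces of the map are glued, whereas conformal moduli are sensitive to microscopic details.

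Conformal convergence has accordingly been proved one model at a time. It is known for mated-CRT maps under the Tutte embedding [GMS21] and for uniform triangulations under the Cardy embedding [HS23]; see also [HWWM26] on circle packings. Closest to this paper are the works of Holden [Hol26] and Holden and Yu [HY26] on tree-weighted maps, and the preprint [OAI26a] on Fortuin–Kasteleyn (FK) maps. The first two use a special coupling of simple random walk with Brownian motion, which makes the ergodic theory of [GMS22] available.

We prove that peanosphere convergence itself implies conformal convergence, under a qualitative decorrelation assumption. The only coupling we use is the one given by Skorokhod's theorem. In fact the contour functions need not converge at all: it is enough that they stay near Brownian motion. We work in infinite volume and with Riemann uniformization, and we do not treat graph distances or other embeddings.

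Several ideas are borrowed. Studying a degenerating modulus at the scale where it is worst is a theme of Kahn's a priori bounds [Kah06]. Bounding moduli uniformly across scales is the basic problem in Cannon's approach to uniformization [Can94]; see also [OAI26b]. Armstrong and Kuusi [AK25] showed that, in Euclidean homogenization, large contrast decreases under coarse-graining. Our isotropy argument is modeled on the absence of invariant line fields in complex dynamics [McM94], and the iteration across annuli comes from [MQ20, GM20].

### 1.1 Main result

A *tile* is an oriented closed disk, glued from finitely many Euclidean triangles, with four distinct marked boundary points. In counterclockwise order these are its entry, right corner, exit and left corner. The two arcs next to the entry are its *past* left and right sides. The other two are its *future* sides.

A sequence of tiles $(T_i)_{i\in\mathbb Z}$ has a left contour function $\mathcal L$ with $\mathcal L_0=0$. On $[i-1,i-\frac12]$ it decreases linearly by the length of the past left side of $T_i$. On $[i-\frac12,i]$ it increases linearly by the length of the future left side. Thus $[i-1,i]$ parameterizes the left half of $\partial T_i$. Define $\mathcal R$ likewise. A *chord* of a function $f$ is a pair $s\le t$ with $f_s=f_t=\min_{[s,t]}f$. Gluing left boundary points along chords of $\mathcal L$, and right boundary points along chords of $\mathcal R$, gives a piecewise flat surface $X$.

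We always assume that $\mathcal L$ and $\mathcal R$ are unbounded below in both time directions. For a finite integer interval $I$, the *cell* $X_I=\bigcup_{i\in I}T_i$ is a closed disk, since each new tile is attached along one arc. Every cell lies in the interior of a larger one, so $X$ is a Riemann surface homeomorphic to the plane. Any two tiles which meet are related by a single chord.

A *model* consists of a stationary sequence $(\xi_i,T_i)$, where the *letters* $\xi_i$ lie in a standard Borel space, constants $b_n\to\infty$, and a translation invariant measurable rule which assigns to $(\xi_i)_{i\in I}$ a finite set of tile sequences indexed by $I$. These are the *versions* on $I$. We require that $(T_i)_{i\in I}$ is a version and that restrictions of versions are versions. The basic case is $\xi_i=T_i$, with a single version.

Fix a two-sided Brownian motion $Z=(L,R)$ with correlation $-\cos(\pi\gamma^2/4)$, and put $Z^n_t=b_n^{-1}(\mathcal L_{nt},\mathcal R_{nt})$. Distances between laws of paths are Prokhorov distances for the local uniform topology. A model is *$\delta$-Brownian* if the following hold for all large $n$.

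- **(P)** The laws of $Z^n$ and $Z$ are within distance $\delta$.
- **(M)** Take at most $1/\delta$ intervals in $[-n/\delta,n/\delta]$ at mutual distance at least $\delta n$. The joint law of their letters is within total variation distance $\delta$ of the product of its marginals.
- **(V)** With probability at least $1-\delta$, every version on $(0,n]$ has contour functions within $\delta b_n$ of the true ones, and differs from the true sequence only at indices $i$ where both $\mathcal L_i-\min_{[0,i]}\mathcal L$ and $\mathcal R_i-\min_{[0,i]}\mathcal R$ are at most $\delta b_n$.

Condition (V) is empty in the basic case.

Let $\phi:X\to\mathbb C$ be injective and holomorphic. Let $\phi_n$ be the complex affine image of $\phi$ which sends the exits of $T_0$ and $T_n$ to $0$ and $1$. Let $\eta_n$ be any continuous curve with $\eta_n(t)\in\phi_n(T_{\lceil nt\rceil})$. Both choices are made measurably. Finally, let $(h,\eta)$ be the $\gamma$-quantum cone and space-filling SLE encoded by $Z$, normalized here by $\eta(0)=0$ and $\eta(1)=1$.

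**Theorem 1.1.** *Suppose that a model is $\delta$-Brownian for every $\delta>0$. Then $X$ is a.s. conformally equivalent to $\mathbb C$, and $(Z^n,\eta_n)\to(Z,\eta)$ in law. Jointly with this, the image of Lebesgue measure under $\eta_n$ converges vaguely to $\mu_h$.*

Since $\eta_n$ is arbitrary, the diameters of the embedded tiles tend to zero locally uniformly.

**Theorem 1.2.** *For each $\epsilon>0$ there is a $\delta>0$, depending only on $\epsilon$ and the law of $Z$, such that in every $\delta$-Brownian model the laws of $(Z^n,\eta_n)$ and $(Z,\eta)$ are within distance $\epsilon$ for all large $n$.*

Here are three applications.

*Mixing sequences.* Theorem 1.1 applies to every absolutely regular ($\beta$-mixing) stationary tile sequence with $Z^n\to Z$ in law. The mixing may be arbitrarily slow, the side lengths may have infinite variance, and the conformal shapes are unrestricted. In particular this covers tree-decorated maps whose Mullin walks have absolutely regular steps and converge to $Z$. Here the tiles are halves of unit squares, entered and exited at the midpoints of their short sides, and $X$ is the quadrangulation associated with the map. Markov chains on the four steps already give every $\gamma\in(0,2)$.

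*FK maps.* For the infinite FK map with $0<q<4$, use the same tiles and Sheffield's i.i.d. burgers and orders. A version on $I$ assigns arbitrary types to the flexible orders with no match in $I$. These occur only when no burger from $I$ remains, and there are $o(\sqrt n)$ of them in probability [She16, GMaS19]. This gives (V), and (P) is [She16, Theorem 2.5]. We thus obtain an infinite-volume counterpart of the conformal part of [OAI26a].

*Fractional Brownian trees.* Write $Z$ as a linear image of two independent Brownian motions, and replace these by fractional Brownian motions with Hurst parameter $H$. Let $\xi_i$ be the increment path on $[i-1,i]$. Let $T_i$ be an equilateral triangle, sized and marked so that its four side lengths are the descents to, and ascents from, the minima of the two coordinates of $\xi_i$. With $b_n=n^H$, this model is $\delta$-Brownian for $H$ close to $1/2$. Indeed, (P) is clear. On separated intervals the cross-covariance of the increments has the smooth kernel $H(2H-1)|s-t|^{2H-2}$. Its Hilbert–Schmidt norm relative to the marginal covariances is $O(|H-\frac12|)$, which gives (M). So Theorem 1.2 applies, although these surfaces have no Brownian limit. We do not prove that $\eta_n$ converges when $H\ne1/2$.

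### 1.2 Preliminaries

#### 1.2.1 Basic notation

We write $B_r(z)$ for an open ball and $\mathbb A(z,r)=\{r<|w-z|<2r\}$. The letter $\ell$ always denotes an integer power of $2$.

The modulus $\operatorname{Mod}\Gamma$ of a path family is the infimal area of a conformal metric giving every path length at least $1$. Its reciprocal is the extremal length. The modulus of the paths joining two disjoint compact sets in a planar open set equals the Dirichlet energy of their capacitary potential [Hes75]. Suppose that, for a.e. $t$ in an interval of length $\Delta$, the level set $\{u=t\}$ contains a path of $\Gamma$ lying in $W$. The coarea formula and Cauchy–Schwarz then give
$$\Delta^2\le\operatorname{Mod}\Gamma\cdot\int_W|\nabla u|^2.\tag{1.1}$$
For quasiconformal maps we refer to [LV73].

#### 1.2.2 Space-filling SLE and quantum cones

We use the following standard facts. The sets $\eta(J)$, for compact intervals $J$, are also called cells.

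**(Q1)** $Z$ determines $(h,\eta)$ up to a similarity, and $Z_{t+\cdot}-Z_t$ determines $\eta(t+\cdot)$ in the same way [DMS21, Theorems 1.9 and 1.11], [GHMS17].

**(Q2)** The curve $\eta$ is continuous and proper, and $\eta(s)=\eta(t)$ exactly when $s,t$ are linked by finitely many chords of $L$ and $R$ [DMS21, Section 8.2]. Cells have non-empty interiors, which are disjoint for non-overlapping intervals. Hence a point is interior to $\eta(J)$ exactly when all its preimages are interior to $J$. A fixed point is a.s. visited once.

**(Q3)** Consider the grid intervals $[k\ell,(k+1)\ell]$. For two of them $J<J'$, the heights strictly between $\min_JL\vee\min_{J'}L$ and the minimum of $L$ between $J$ and $J'$ parameterize a common boundary arc of the two cells. We call it, and its analogue for $R$, a *seam*. Outside a closed totally disconnected set, every point is either interior to a cell or *regular*. A regular point has a Jordan neighborhood which one seam cuts into two domains, each interior to one of the two cells. Regular points are dense in each seam. This holds because the cell boundaries are locally finitely many flow lines, which merge or else meet in totally disconnected sets [MS17].

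**(Q4)** Modulo parameterization, $\eta$ is independent of $h$ and its law is invariant under similarities. It is a function of a whole-plane GFF $h'$, defined modulo a fixed additive period [MS17]. The segments of $\eta$ in a bounded open set $V$ are determined by $h'$ near $\overline V$ [GMS19, Section 2]. Their parameterizations, and the increments of $Z$ along them, are determined by $(h,h')$ near $\overline V$. Adding a constant $c$ to $h$ multiplies times by $e^{\gamma c}$ and lengths by $e^{\gamma c/2}$.

**(Q5)** In the circle average embedding, $h$ agrees in law on the unit disk with a whole-plane GFF minus $\gamma\log|\cdot|$ [DMS21, Section 4.3]. The circle average embeddings of $h-c$ are dilations of one another, and their unit disks exhaust the surface as $c\to\infty$.

The local almost sure statements below are unaffected by dilations. By (Q5), when proving them we may work on a compact set where $h$ is mutually absolutely continuous with a whole-plane GFF.

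### 1.3 Gluing patterns

In this subsection we reduce both theorems to a statement about one number $a_m$, which measures conformal distortion at scale $m$.

Like a tile, a cell has four sides. We parameterize past sides by length from the entry and future sides by length from the exit. This *depth* is measured in units of $b_m$ for a cell of $m$ tiles, and of $|J|^{1/2}$ for $\eta(J)$. A *port* is a choice of side together with a compact rational interval of positive depths. It *fits* if the side is longer than its largest depth.

A *gate* consists of a future port of one cell and a past port of another, of equal length, both left or both right. A *pattern* $\pi$ is a closed walk on $N$ labeled cells in which each step is assigned a gate between the two cells. Each visit to a cell thus designates two of its ports. A *shift* of a gate is a translation of depths under which its two ports overlap in at least half their length.

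Given $N$ discrete cells and a shift for each gate, a *circuit* is a cyclic list of paths, one for each visit. Each path runs within its cell between the two designated ports, and consecutive paths meet at points identified by the shift. For intervals $I_1,\dots,I_N$ of equal length, set
$$Y_\pi(I_1,\dots,I_N)=\sup_{\text{versions, shifts}}\big(\text{extremal length of the family of circuits}\big).$$
Metrics here live on the disjoint union of the cells. The supremum over shifts matters, since we know nothing about the microscopic offsets with which distant cells are glued.

We put $Y_\pi=\infty$ if some port fails to fit in some version. Otherwise $Y_\pi<\infty$. To see this, choose an independent uniform point in each overlap. In a fixed piecewise flat disk, the mean $\rho$-distance between two uniform boundary points is at most a constant times $\|\rho\|_2$.

In the continuum, the *times* of a past left port $[x,y]$ of $\eta([s,t])$ are those $u\in[s,t]$ with $L_u=\min_{[s,u]}L$ and $(L_s-L_u)/\sqrt{t-s}\in[x,y]$. The other sides are treated similarly. A port is *attached* to a component $O$ of $\operatorname{int}\eta(J)$ if it fits and its times have a neighborhood $\mathcal N$ with $\eta(\mathcal N)\cap\operatorname{int}\eta(J)\subset O$. A tuple of cells is *feasible* for $\pi$ if the two ports of each visit are attached to a common component.

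Let $\mathbf z$ denote the tuple of increment paths on the $N$ intervals, rescaled to $[0,1]$ in the above units. By (Q2), feasibility is an event $\{\mathbf z\in\mathcal J_\pi\}$. Let $\mathbf W$ be the law of $N$ independent copies of $Z|_{[0,1]}$.

Given a finite set $\Pi$ of patterns and $\epsilon_0>0$, choose $\mathbf W$-continuity sets $\mathcal J'_\pi$ with $\mathbf W(\mathcal J'_\pi\triangle\mathcal J_\pi)<\epsilon_0/2$. Using the intervals $I_i=(2im,2im+m]$, define
$$a_m=\min\big\{a\in[1,\infty]:\ \mathbb P[\mathbf z\in\mathcal J'_\pi,\ Y_\pi>a]\le\epsilon_0\ \text{ for all }\pi\in\Pi\big\}.$$

An *admissible sequence* is a sequence of integers $n\to\infty$, each with its own model, such that for all fixed $\delta>0$ and $\ell\le1$, conditions (P), (M), (V) eventually hold at scale $\lfloor\ell n\rfloor$. Then $b_{\lfloor\ell n\rfloor}/b_n\to\sqrt\ell$ by convergence of types.

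**Proposition 1.3.** *One can choose $\Pi$ and $\epsilon_0$, depending only on the law of $Z$, with the following property. Take an admissible sequence and finite numbers $A_n$ such that, for each $\ell\le1$, eventually $a_{\lfloor\ell n\rfloor}\le A_n$.*

*(a) If $A_n\to\infty$, then $a_n/A_n\to0$.*

*(b) If $A_n$ is constant, then $(Z^n,\eta_n)\to(Z,\eta)$ in law.*

*Proof of Theorems 1.1 and 1.2.* Fitting is an open condition and holds on $\mathcal J_\pi$. So along any admissible sequence $\limsup\mathbb P[\mathbf z\in\mathcal J'_\pi,\,Y_\pi=\infty]<\epsilon_0$. It follows that for small $\delta$, every $\delta$-Brownian model has $a_m<\infty$ for all large $m$.

We claim that there is an $A$ such that, for small $\delta$, every $\delta$-Brownian model has $\limsup a_m<A$. Otherwise, for each $k$ some $(1/k)$-Brownian model has $\limsup a_m\ge k$. In this model there are arbitrarily large $n$ with $a_n\ge k/2$ and $a_m\le2a_n$ for $n/k\le m\le n$. Indeed, take $a_n$ near the limsup if that is finite, and take a record value otherwise. This gives an admissible sequence contradicting (a), with $A_n=2a_n$.

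A sequence of counterexamples to Theorem 1.2 would now contradict (b). Applying (b) to a fixed model gives the convergence of curves in Theorem 1.1. The measures are treated at the end of Section 5.2. Finally, suppose $X$ were hyperbolic with positive probability. Taking $\phi$ onto the unit disk on that event would make the $\eta_n$ uniformly bounded there, whereas $\eta$ is unbounded. ∎

### 1.4 Outline

It remains to prove Proposition 1.3. Section 2 couples the surfaces with LQG. Section 3 bounds their moduli by $A_n$ times a Euclidean constant. Section 4 shows that limiting moduli have no preferred direction. In Section 5 we deduce (a) and (b), since a failure of either would produce such a direction.

## 2 The coupling

Fix an admissible sequence and numbers $A_n$ as in Proposition 1.3. It suffices to prove the conclusions along a subsequence.

Call $J=[t,t+\ell]$ *rational* if $t$ is a dyadic rational and $\ell\le1$. It corresponds to the $\lfloor\ell n\rfloor$ tiles following $\lfloor tn\rfloor$. We record the following countably many variables:

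- the path $Z^n$, and for each rational interval the least $\delta$ for which the event in (V) holds;
- $Y_\pi/A_n$, for $\pi\in\Pi$ and each tuple of disjoint rational intervals of equal length;
- for each grid interval $J$ of length at most $1$, and all finite unions $W,W_0,W_1$ of rational subintervals of $J$, the modulus of the paths in the tiles of $W$ joining those of $W_0$ to those of $W_1$.

In the last item we use one version on $J$, chosen by a fixed rule, and round relative to the left endpoint of $J$.

The real variables lie in the compact space $[0,\infty]$. After passing to a subsequence and applying Skorokhod's theorem, everything converges a.s. Write $\mathbf Y_\pi$ for the limits in the second item and $D_J$ for the collection of limits in the third.

Let $U$ be an independent uniform variable on $[0,1]$. From now on we take the fields $(h,h')$ to be encoded by $Z_{U+\cdot}-Z_U$, with a uniform rotation, and we keep the original time for $\eta$. By (Q1) this changes $\eta$ only by a similarity. Note that $U$ is independent of the fields.

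**Lemma 2.1.** *Given $(h,h',U)$, limit variables built from disjoint sets of intervals are independent. The conditional law of each is a function of the increments of $Z$ on its own intervals. This function does not depend on the positions of the intervals.*

*Proof.* Each recorded modulus or $Y_\pi$ depends only on the letters in its intervals. By (V), so do the increments of $Z^n$ there, up to $o(1)$. By (M) and stationarity, the limiting pairs (increments, variable) on disjoint sets are independent, with laws that do not depend on position. They are also independent of the increments on any finite union of rational intervals disjoint from these sets. Let this union exhaust the complement and use the continuity of $Z$. ∎

Let $q_{\pi,\ell}(\mathbf z)$ be the conditional probability that $\mathbf Y_\pi>1$ for intervals of length $\ell$. Put $q_{\pi,\ell}=0$ for $\ell>1$. The definition of $a_m$ and the portmanteau theorem give
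$$\int_{\mathcal J_\pi}q_{\pi,\ell}\,d\mathbf W\le2\epsilon_0\qquad\text{for all }\pi\in\Pi\text{ and all }\ell.\tag{2.1}$$

Define $p_n(x)=\eta(i/n)$, where $i$ is the least index with $x\in T_i$. The same formula applies in versions. The *image* of a set means its image under $p_n$, and its *size* is the diameter of its image. Write $\widehat V=p_n^{-1}(V)$. If $V$ is bounded, then $\widehat V$ involves only indices of order at most $n$.

**Lemma 2.2.** *Almost surely, the following hold with errors $o(1)$ which are uniform over bounded regions of the plane.*

1. *Tiles which meet, in $X$ or in a version on a fixed rational interval, have images within distance $o(1)$.*
2. *Given a path from $p_n(x)$ to $p_n(y)$, there is a path from $x$ to $y$ in $X$ whose image lies within $o(1)$ of it.*
3. *If a loop in $X$ winds around $x$, then $p_n(x)$ is within $o(1)$ of the convex hull of the image of the loop.*
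4. *Fix $z,r$. For large $n$, a loop whose image stays in $\{1.1r<|w-z|<1.9r\}$ and winds once around $z$ has the same non-zero winding number about all points of $\widehat B_{1.05r}(z)$.*
5. *Fix a rational $J$ and a compact $K\subset\operatorname{int}\eta(J)$. For large $n$, the tiles with $\eta(i/n)\in K$, and the gluings between them, are the same in all versions on $J$.*

*Proof.* (1) Limits of discrete chords are chords of $L$ or $R$, so this follows from (Q2).

(2) Take a fine grid. By (Q2), the grid cells containing a given point are connected to each other by chords. A chord between two non-consecutive grid intervals implies that their minima are both at most the minimum in between. Almost surely this inequality is strict. It therefore persists for large $n$, and the two discrete cells meet. So the discrete cells corresponding to those met by the path have connected union.

(3) For large fixed $T$, the tiles of index greater than $Tn$ form a connected non-compact set which misses the loop. The winding number vanishes there, and likewise for indices below $-Tn$. Any other $x$ whose image is at a fixed positive distance from the convex hull can be joined to these tiles, by (2), without meeting the loop.

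(4) The winding number is constant on this set by (2). Let $G$ be the interior of a large cell $X_{(-Tn,Tn]}$. By (1) and a partition of unity, there is a continuous $f:G\to\mathbb C$ within $o(1)$ of $p_n$. The winding of an image is understood through $f$. If the constant were zero, the loop would be null-homologous in $G\setminus f^{-1}(z)$, and its image under $f$ could not wind around $z$.

(5) On $\eta^{-1}(K)$, both $L$ and $R$ exceed their running minima in $J$ by a fixed amount. So these tiles agree, by (V). If two of them are joined by an $\mathcal L$-chord in some version, then $\mathcal L$ stays macroscopically above its running minimum in between. All intermediate tiles then agree as well, so the gluing is the same. The same applies to $\mathcal R$. ∎

## 3 Euclidean bound for the modulus

Let $\Gamma_n(z,r)$ be the family of paths in $X$ of size at least $r/2$ with image in $B_{10r}(z)$. This section proves the following.

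**Proposition 3.1.** *If $\Pi$ contains a certain finite set of patterns and $\epsilon_0$ is small enough, then a.s., for all $z$ and $r$,*
$$\limsup_n A_n^{-1}\operatorname{Mod}\Gamma_n(z,r)\le C,$$
*where $C$ is a universal constant.*

### 3.1 Rings in one annulus

A *ring* of type $(\pi,\ell)$ in $\mathbb A(z,r)$ is a tuple of disjoint intervals $J_i=[t_i,t_i+\ell]$ which is feasible for $\pi$ and satisfies three further conditions.

- The cells have diameter less than $r/100$ and lie in $\{1.2r<|w-z|<1.8r\}$.
- The two ports of each gate lie in a seam between their cells, where they overlap in more than half their length.
- The closed walk through the cells winds once around $z$.

These three conditions are open in $\mathbf t=(t_i)$. Feasibility need not be, but we have the following substitute. On the set of tuples with disjoint interiors, the law of $\mathbf z(\mathbf t)$ is always $\mathbf W$. Approximating a bounded Borel function $f$ in $L^1(\mathbf W)$ by continuous functions shows that
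$$\mathbf t\mapsto f(\mathbf z(\mathbf t))\quad\text{is continuous in probability on this set.}\tag{3.1}$$

Given functions $(q_{\pi,\ell})$, call an annulus *promising* if, for some $\pi\in\Pi$ and some $\ell$, the rings with $q_{\pi,\ell}(\mathbf z)<e^{-80}$ have positive Lebesgue measure in $\mathbf t$. By (Q4), this event is determined by the two fields near the annulus.

**Lemma 3.2.** *For each $\epsilon>0$ there are $\Pi$ and $\epsilon_0$ such that, for every family of functions satisfying (2.1), the annulus $\mathbb A(\frac12,\frac1{100})$ in the circle average embedding is promising with probability at least $1-\epsilon$.*

*Proof.* Take a grid fine enough that the cells meeting the annulus are small. Choose a loop around the middle of the annulus which avoids the exceptional set in (Q3). Cover it by finitely many balls interior to cells and Jordan neighborhoods of regular points. This yields a closed walk through components of cell interiors which winds once, with consecutive components facing each other across regular arcs. Choose nearly matching rational ports inside these arcs.

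The resulting tuple satisfies all the conditions for a ring, except that some of its intervals may share endpoints. Moving the intervals slightly apart preserves the three open conditions. By (3.1) and Fubini's theorem, it a.s. preserves feasibility for a set of displacements of positive measure. Only countably many grid tuples and patterns are involved. So a.s. the rings of some type have positive measure.

We can therefore choose a finite set of types, and numbers $T,v>0$, such that with probability at least $1-\epsilon/2$ the rings of one of these types in $[-T,T]^N$ have measure at least $v$. For each type, (2.1) bounds the expected measure of the disjoint feasible tuples in $[-T,T]^N$ with $q_{\pi,\ell}\ge e^{-80}$ by $2e^{80}(2T)^N\epsilon_0$. Take $\epsilon_0$ small and apply Markov's inequality. ∎

### 3.2 Iteration across scales

Call an annulus *good* if it contains a ring of rational intervals with $\mathbf Y_\pi\le1$.

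**Lemma 3.3.** *For suitable $\Pi$ and $\epsilon_0$, a.s. every non-zero point lies in $B_{r/10}(z)$ for good annuli $\mathbb A(z,r)$ with $r$ arbitrarily small.*

*Proof.* First replace $h$ by a whole-plane GFF, normalized away from the region considered. Fix $z$ and put $r_j=8^{-j}$. Let $\mathcal F_j$ be generated by both fields outside $B_{4r_j}(z)$. The event that $\mathbb A(z,r_j)$ is promising belongs to $\mathcal F_{j+1}$.

Given $\mathcal F_j$, each field in this ball is a zero-boundary GFF plus a harmonic function. Let $E_j$ be the event that both harmonic functions oscillate by at most $M$ on $B_{3.5r_j}(z)$. By [MQ20, Proposition 4.3] (see also [GM20, Section 3]), $M$ can be chosen so that $E_j$ occurs for at least half of the $j\in[k,2k)$, except with probability $O(e^{-20k})$.

On $E_j$, rescale the ball to $B_4(0)$ by the LQG coordinate change. Then subtract from $h$ a suitable $\mathcal F_j$-measurable multiple of $\gamma^{-1}\log2$, and from $h'$ a multiple of its period. Both harmonic parts are now bounded on $B_{3.5}(0)$ in terms of $M$ and $\gamma$. This operation multiplies times by a power of $2$. It therefore only reindexes the family $(q_{\pi,\ell})$, which preserves (2.1).

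By the Cameron–Martin theorem, the resulting conditional laws on $\{1/2<|w|<3\}$ are uniformly absolutely continuous with respect to the corresponding law in Lemma 3.2. So by that lemma we can make the conditional probability of not being promising as small as we like on $E_j$. Multiplying these conditional bounds, we find that at least $k/4$ of the annuli with $j\in[k,2k)$ are promising, except with probability $O(e^{-20k})$.

A compact set contains $O(8^{4k})$ points of $\frac{r_{2k}}{100}\mathbb Z^2$. By Borel–Cantelli, for large $k$ each of them has at least $k/4$ promising annuli. By absolute continuity the same holds for the quantum cone away from $0$.

By (3.1) and Fubini's theorem, a.s. almost every tuple $\mathbf t$ is a limit of dyadic tuples along which both $q_{\pi,\ell}$ and the indicator of feasibility converge to their values at $\mathbf t$. Thus every small promising annulus contains a rational ring with $q_{\pi,\ell}<e^{-80}$. Select one as a function of $(h,h',U)$. Rings in disjoint annuli use disjoint intervals. By Lemma 2.1, the conditional probability that $k/4$ selected rings all have $\mathbf Y_\pi>1$ is at most $e^{-20k}$. A second application of Borel–Cantelli concludes the proof. ∎

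The lemma remains true if $\Pi$ is enlarged or $\epsilon_0$ is decreased.

### 3.3 Proof of Proposition 3.1

Consider first one good annulus $\mathbb A(z,r)$. Let $E$ and $F$ be the unions of the tiles with $|\eta(i/n)-z|\le r$ and $|\eta(i/n)-z|\ge2r$. Let $u$ be their capacitary potential and $e$ its energy.

For large $n$, the true gluings are shifts of the gates of the ring, so its circuits are loops in $X$. By Lemma 2.2(3) and (4), such a loop has a constant non-zero winding number about $E$ and winding number zero about $F$. The flux of $u$ across it is therefore a non-zero multiple of $e$. The metric $|\nabla u|$ thus gives each circuit length at least $e$, and it has area $e$. Hence $e\le Y_\pi\le2A_n$ for large $n$. In other words, the paths crossing the annulus have modulus at most $2A_n$.

Now fix arbitrary $z,r$, and put $K=\overline B_{10r}(z)\setminus B_{r/10}(0)$. Each path of $\Gamma_n(z,r)$ has a subpath $\alpha$ of size at least $r/10$ with image in $K$. By Lemma 3.3, compactness and the Vitali lemma, there are finitely many good annuli $\mathbb A(z_i,s_i)$, with $s_i<r/1000$, such that the balls $B_{s_i/10}(z_i)$ are disjoint and their triples cover $K$. In particular $\sum s_i^2\le Cr^2$.

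Let $\rho_i$ be a metric of area at most $3A_n$ which gives each crossing of the $i$th annulus length at least $1$. Then $\rho=\max_is_i\rho_i$ has area at most $CA_nr^2$.

Consider the indices $i$ for which the image of $\alpha$ meets $B_{s_i/2}(z_i)$. For large $n$, the corresponding balls $B_{4s_i}(z_i)$ have connected union containing that image. By the Vitali lemma, some disjoint subfamily has $24\sum s_i\ge r/10$. The path $\alpha$ crosses these annuli along disjoint subpaths. Its $\rho$-length is therefore at least $r/240$. ∎

## 4 Isotropy of the limiting moduli

Consider the sets
$$V=(-2,2)\times(-1,1),\qquad V_0=V\cap\{|x|<\tfrac12\},\qquad V_1=V\cap\{|x|>\tfrac32\},$$
moved by the map $w\mapsto z+re^{i\theta}w$. Let $\operatorname{Mod}_n(V;V_0,V_1)$ be the modulus of the paths in $\widehat V$ from $\widehat V_0$ to $\widehat V_1$. Define
$$C(z,r,\theta)=\sup\ \limsup_n\operatorname{Mod}_n(V';V_0',V_1'),\qquad c(z,\theta)=\limsup_{r\to0}C(z,r,\theta),$$
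where the supremum is over relatively compact open subsets $V',V_0',V_1'$ of $V,V_0,V_1$.

Suppose that $\overline V\subset\operatorname{int}\eta(J)$ for a grid interval $J$. We can fit a finite union of rational intervals between $\eta^{-1}(\overline{V'})$ and $\eta^{-1}(V)$, and likewise for $V_0,V_1$. By Lemma 2.2(5), $C(z,r,\theta)$ is then a supremum of entries of $D_J$, selected by $\eta|_J$. Since those entries are true limits, we also get
$$C(z,r,\theta)\le\liminf_n\operatorname{Mod}_n(V;V_0,V_1).\tag{4.1}$$

**Proposition 4.1.** *Almost surely, for Lebesgue-a.e. $z$, the value $c(z,\theta)\in[0,\infty]$ is the same for all rational $\theta$.*

*Proof.* Fix $\theta$ and let $\Theta(z)=\arctan c(z,\theta)$. Let $\overline\Theta(z)$ be its conditional expectation given $(h,h',U)$. A fixed $z\ne0$ is a.s. interior to the cell of a grid interval $J_k(z)$ of length $2^{-k}$, for every $k$. For $z\ne w$ the intervals $J_k(z)$ and $J_k(w)$ are eventually disjoint. By Lemma 2.1, $\Theta(z)$ and $\Theta(w)$ are conditionally independent. Thus $\int_B(\Theta-\overline\Theta)$ has zero second moment for every ball $B$, and a.s. $\Theta=\overline\Theta$ almost everywhere.

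Fix $z$. By Lemma 2.1, for every $k$ the variable $\overline\Theta(z)$ is a deterministic function of the curve $\eta-z$ and the increments of $Z$ on $J_k(z)$, with time measured from the start of that interval. Let $t_z$ be the time at which $z$ is visited, and let $u_k$ be the fractional part of $2^kt_z$. By (Q4), $\overline\Theta(z)$ is measurable with respect to
$$\sigma\big(h|_{B_r(z)},\ h'|_{B_r(z)},\ u_k\big)\qquad\text{for all }r>0\text{ and all }k.$$
Because of the shift $U$, the variable $u_0$ is uniform and independent of the fields. The three decreasing families of $\sigma$-algebras are independent, and each has trivial intersection. So $\overline\Theta(z)$ is a.s. constant.

This constant is unchanged if we replace the law of $h$ near $z$ by an equivalent one. Choose a whole-plane GFF normalized on a large circle centered at $z$. Rotation about $z$ then preserves the law of $(h,\eta)$ and the increments of $Z$, while it changes $\theta$. So the constant does not depend on $\theta$. Fubini's theorem concludes the proof. ∎

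## 5 Conclusion of the proof

### 5.1 The unbounded case

Here $A_n\to\infty$. We show that a circuit can cross the interior of a cell, and then a gate, at a cost $o(A_n)$ in extremal length.

#### 5.1.1 Crossing an interior

**Lemma 5.1.** *Almost surely, the following holds for every bounded domain $\Omega$, compact $K\subset\Omega$ and $\delta>0$. The extremal length of the paths in $\operatorname{int}\widehat\Omega$ joining $E$ to $F$ is $o(A_n)$, uniformly over disjoint continua $E,F\subset\widehat K$ of size at least $\delta$.*

*Proof.* Suppose not. Along a subsequence, which may be random, there are such continua $E_n,F_n$ whose capacitary potentials $\psi_n$ have energy $O(1/A_n)$.

We first note that regular level curves of $\psi_n$ cannot be small. A level curve of small size, with image well inside $\Omega$, would be a Jordan curve. By Lemma 2.2(3) its inside would also be small, and so would contain neither $E_n$ nor $F_n$. This contradicts the maximum principle.

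Let $z\in\Omega$ and let $r$ be small. Join two points $x,y\in\widehat B_r(z)$ by a path in $\widehat B_{2r}(z)$. Each regular level between $\psi_n(x)$ and $\psi_n(y)$ meets this path, so it contains a member of $\Gamma_n(z,r)$ inside $\widehat B_{3r}(z)$. By (1.1) and Proposition 3.1, for large $n$,
$$|\psi_n(x)-\psi_n(y)|^2\le C\,\nu_n(B_{3r}(z)).\tag{5.1}$$
Here $\nu_n$ is $A_n$ times the image of the energy measure of $\psi_n$ under $p_n$.

Pass to a further subsequence along which $\nu_n$ converges weakly to a finite measure $\nu$, and the images of $E_n,F_n$ converge in the Hausdorff sense. We also arrange that, for each $w$ in a countable dense set, $\psi_n(x_n)$ converges for one sequence with $p_n(x_n)\to w$.

For any $w$, let $\psi^+(w)$ and $\psi^-(w)$ be the largest and smallest limit points of $\psi_n(x_n)$ over all sequences with $p_n(x_n)\to w$. By (5.1), all values of $\psi^\pm$ on $B_r(z)$ lie within $C\nu(\overline B_{3r}(z))^{1/2}$ of each other. This has three consequences.

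- The two functions agree, and are continuous, off the atoms of $\nu$.
- Since $\nu(\overline B_{3r}(z))=O(r^2)$ for a.e. $z$, they are differentiable a.e. by Stepanov's theorem.
- The mollification of $\psi^+$ at scale $r$ has gradient at most $Cr^{-1}\nu(\overline B_{3r}(z))^{1/2}$. This is locally bounded in $L^2$, so $\psi^+\in W^{1,2}_{\rm loc}(\Omega)$.

The limits of the images of $E_n$ and $F_n$ are non-degenerate continua. They contain non-atoms, at which $\psi^+$ equals $0$ and $1$ respectively. So $\psi^+$ is not a.e. constant. On a set of $z$ of positive area, $\psi^+$ and $\psi^-$ therefore have the same value and the same gradient $v\ne0$. At such a point,
$$\limsup_n\ \sup_{x\in\widehat B_{3r}(z)}\big|\psi_n(x)-\psi^+(z)-v\cdot(p_n(x)-z)\big|=o(r).\tag{5.2}$$

Suppose that $e^{i\theta}$ is nearly parallel to $v$. By (5.2), $\psi_n$ changes by at least $|v|r/2$ along every path from $\widehat V_0$ to $\widehat V_1$. Its energy tends to zero, so (4.1) gives $c(z,\theta)=0$.

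Suppose instead that $e^{i\theta}$ is nearly perpendicular to $v$. Use Lemma 2.2(2) to lift the short axis of $V$. Each regular level within $|v|r/10$ of $\psi^+(z)$ meets the lift. The level curve through the meeting point is not small, so it leaves $\widehat V$. Until it does, (5.2) keeps it away from the long sides. It thus joins $\widehat V'_0$ to $\widehat V'_1$ in $\widehat V'$, for fixed relatively compact subsets. By (1.1) the modulus of these paths tends to infinity, so $c(z,\theta)=\infty$.

This contradicts Proposition 4.1. ∎

#### 5.1.2 Crossing a gate

We cross a gate using many small pairs of cells in parallel. The next lemma describes one cell of such a pair.

**Lemma 5.2.** *There are disjoint rational intervals $P_1<P_2$, numbers $y$, $D$ and $0<\sigma\le|P_2|/100$, and a positive probability event $G$ depending on $Z|_{[0,2]}$, on which:*

1. *the past left ports $P_1,P_2$ of $\eta([1,2])$ are attached to a common component;*
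2. *the times of $P_1$ are mapped into $\operatorname{int}\eta([0,2])$;*
3. *$|L_1-y|<\sigma$, $\ \min_{[0,2]}L>-D$, and $L_1-\min P_2<\min_{[0,1]}L-2\sigma$.*

*Proof.* By (Q3) and countability, (1) has positive probability for some $P_1<P_2$. Independently and with positive probability, $L_1-\min_{[0,1]}L$ lies strictly between these two intervals. Then $P_1$ lies in a seam between $\eta([0,1])$ and $\eta([1,2])$, so it contains an arc of regular points. Shrinking $P_1$ gives (2) with positive probability. Finally choose $\sigma$, then $y$ and $D$, so that (3) also holds with positive probability. ∎

The *left link* is the pattern with two cells and two gates. The gates join the past left ports $P_1,P_2$ of the first cell to the future left ports $P_1,P_2$ of the second. Define the right link analogously, and add both to $\Pi$. We call $P_1$ the *shallow* port and $P_2$ the *deep* port.

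**Lemma 5.3.** *If $\epsilon_0$ is small enough, the following holds. Fix a gate between the cells of two disjoint unit grid intervals. There is a $c_1>0$ such that, with probability tending to $1$ as $\ell\to0$, if both ports fit then for every shift there are at least $c_1\ell^{-1/2}$ disjoint pairs of rational subintervals of length $\ell$, one in each unit interval, such that:*

1. *the link variable $\mathbf Y$ of the pair is at most $1$;*
2. *the deep ports lie inside the ports of the gate, and the shift matches them up to an error of at most $|P_2|\sqrt\ell/20$;*
3. *the times of the shallow ports are mapped into the interiors of the unit cells.*

*Proof.* We treat a left gate. Rescale so that the small intervals have length $1$ and the large ones length $1/\ell$. We run $Z$ forward from the start of the interval with the past port, and backward from the end of the other. These two Brownian motions are independent, and we continue them independently beyond their intervals.

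Fix a shift in $\sigma\mathbb Z$. Choose depths $x_j$ in the past port, spaced $D+|y|+\max P_2+3\sigma$ apart and at least this far inside the overlap. Let $x_j'$ be the corresponding depths in the future port. There are at least a constant times $\ell^{-1/2}$ of them.

Let $\tau_j$ be the first time at which the forward path reaches depth $x_j$, and let $s$ be the integer in $[\tau_j+1,\tau_j+2)$. Ask that $|L-L_{\tau_j}|<\sigma$ on $[\tau_j,s]$ and that $G$ occur for $Z_{s+\cdot}-Z_s$. Then $s+2<\tau_{j+1}$. By Lemma 5.2(3), the deep port of $[s+1,s+2]$ lies below the previous running minimum. It is thus on the past side of the large cell, within $2\sigma$ of the depths $x_j-y+P_2$. Its shallow port is interior by Lemma 5.2(2). Make the same request of the backward path at depth $x_j'$.

By the strong Markov property, both requests succeed with conditional probability at least some $p_0>0$, given the earlier trials. Here $p_0$ depends only on the law of $Z$. On success the pair is feasible for the link. Its increments have conditional law $\mathbf W$. By (2.1), the conditional probability that it is feasible and has $q>1/2$ is at most $4\epsilon_0$. Take $\epsilon_0<p_0/8$. Then, except with probability exponentially small in $\ell^{-1/2}$, a fixed fraction of the trials succeed with $q\le1/2$. By Lemma 2.1, with a similar error, a fixed fraction of these have $\mathbf Y\le1$.

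Only $O(\ell^{-1/2})$ shifts in $\sigma\mathbb Z$ are needed, so a union bound handles them all. An arbitrary shift is within $\sigma$ of one of them, which gives a matching error of at most $5\sigma$. If the ports fit, all successful trials end inside the large intervals. ∎

*Proof of Proposition 1.3(a).* Fix $\pi\in\Pi$ and suppose that the cells $\eta([2i,2i+1])$ are feasible. Take a small $\ell$ for which the event of Lemma 5.3 holds at every gate. Each small interval contains a time of the corresponding large port. For small $\ell$, its shallow port is therefore mapped to a compact subset of the component to which the large port is attached.

Let $n$ be large. Take any versions, any shifts, and any metric $\rho$ of area $1$. At each gate, one of the pairs from Lemma 5.3 has $\rho$-area at most $\sqrt\ell/c_1$. Its two small cells are versions, and their deep ports are glued by a legitimate shift. Since $Y\le2A_n$ for the link, there is a path from one shallow port, through the gate, to the other, with $\rho$-length at most $C\ell^{1/4}A_n^{1/2}$.

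Each half of this path runs from a compact subset of the relevant component $O$ to the boundary of the unit cell. So it contains a subpath of size at least $\delta$ with image in a compact $K\subset O$. Here $K$ and $\delta$ do not depend on $n$ or on our choices, since there are finitely many small intervals.

At each visit of $\pi$ to a cell we have two such subpaths over the same component. By Lemmas 2.2(5) and 5.1, they intersect or can be joined within the version by a path of $\rho$-length $o(A_n^{1/2})$. Concatenating gives a circuit, so $\mathbf Y_\pi\le C\sqrt\ell$.

Letting $\ell\to0$ shows that $\mathbf Y_\pi=0$ a.s. on $\{\mathbf z\in\mathcal J_\pi\}$. For each $\epsilon>0$ we obtain
$$\limsup_n\mathbb P[\mathbf z\in\mathcal J'_\pi,\ Y_\pi>\epsilon A_n]\le\mathbf W(\mathcal J'_\pi\setminus\mathcal J_\pi)<\epsilon_0 .$$
Thus $a_n\le\epsilon A_n$ for large $n$. ∎

### 5.2 The bounded case

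*Proof of Proposition 1.3(b).* We first prove a three-point inequality. Suppose that $x_n,y_n,y_n'\in X$ have images converging to $z,w,w'$, where $r=|z-w|>0$ and $|z-w'|\le2r$. We claim that
$$\limsup_n\frac{|\phi_n(x_n)-\phi_n(y_n')|}{|\phi_n(x_n)-\phi_n(y_n)|}\le\Lambda\tag{5.3}$$
for a deterministic $\Lambda$.

Join $x_n$ to $y_n'$ in $\widehat B_{3r}(z)$. Consider a circle around $\phi_n(x_n)$ whose radius is larger than the denominator and smaller than the numerator. Its preimage meets this path. The component of the preimage through the meeting point either leaves every compact subset of $X$, or is a Jordan curve enclosing $x_n$ and $y_n$. In the second case its size is at least $r-o(1)$ by Lemma 2.2(3). In both cases it contains a path of $\Gamma_n(z,r)$. Now apply (1.1) to $\log|\phi_n-\phi_n(x_n)|$. The logarithm of the ratio is at most $2\pi\operatorname{Mod}\Gamma_n(z,r)$, so Proposition 3.1 gives (5.3).

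Iterating (5.3) from the two normalizing points shows that $\phi_n$ is bounded on $\widehat B_R(0)$, uniformly in large $n$, for each $R$.

It also gives asymptotic equicontinuity. Suppose that $x_n,y_n'$ have images converging to the same $z$, while $|\phi_n(x_n)-\phi_n(y_n')|\ge\epsilon$. Choose points whose images converge to $z+4^{-k}$, for $k\ge1$. Two applications of (5.3) show that their values under $\phi_n$ are asymptotically at mutual distance at least $\epsilon/\Lambda^2$. This contradicts boundedness.

Every subsequence therefore has a further subsequence along which $\phi_n-F\circ p_n\to0$, uniformly on each $\widehat B_R(0)$, for some continuous $F$. By (5.3) and the normalization, $F$ is injective and has bounded linear dilatation. So $F$ or $\overline F$ is a quasiconformal homeomorphism of $\mathbb C$.

Lift a large circle to $X$. Its image under $\phi_n$ winds around any given compact set $K$, for large $n$. Since $\phi_n(X)$ is simply connected, Lemma 2.2(3) gives an $R$ such that
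$$K\subset\phi_n\big(\widehat B_R(0)\big)\qquad\text{for large }n.\tag{5.4}$$
Hence, if $V'$ is relatively compact in a bounded open set $V''$, then eventually $F(V')\subset\phi_n(\widehat V'')$ and $\phi_n(\widehat V')\subset F(V'')$. Modulus is conformally invariant and continuous along increasing families. It follows that $C(z,r,\theta)$ is the modulus of the paths in $F(V)$ from $F(V_0)$ to $F(V_1)$.

At a.e. $z$, the map $F$ is differentiable with invertible derivative. There $c(z,\theta)$ is twice the modulus of the paths joining the two sides of length $2$ in a rotated $1\times2$ rectangle, after applying $DF(z)$. This is continuous in $\theta$. In the two principal directions it equals $4\lambda$ and $4/\lambda$, where $\lambda$ is the ratio of the singular values of $DF(z)$. Proposition 4.1 forces $\lambda=1$ a.e. So $F$ is conformal or anticonformal.

To determine which, traverse $\partial X_{(0,n]}$ counterclockwise, along its right sides and then its left sides. Its image converges to the corresponding boundary loop of $\eta([0,1])$, which has winding number $1$ about interior points. Its image under $\phi_n$ has winding number $0$ or $1$ about every point off it. So $F$ preserves orientation, and
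$$F(w)=\frac{w-\eta(0)}{\eta(1)-\eta(0)}.$$
The limit does not depend on the subsequence. Thus $\eta_n\to F\circ\eta$ locally uniformly, almost surely, which proves (b).

Finally, (5.4) and the injectivity of $\phi_n$ show that $\eta_n$ visits a given compact set only during a bounded time interval, uniformly in large $n$. The images of Lebesgue measure therefore converge vaguely. This completes the proof of Theorem 1.1. ∎
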